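\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,a4wide,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{Truncation and locality of long-range percolation with arbitrary kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study long-range percolation (LRP) on $\Z^d$, $d\ge2$, with connection probabilities $1-e^{-\beta J(x-y)}$, where $J$ is any symmetric kernel whose support is not contained in a line. We prove that, throughout the supercritical phase, an infinite cluster survives the deletion of all sufficiently long edges, and that the critical value depends continuously on $J\in\ell^1$. No decay or regularity of $J$ is assumed. Both facts follow from a finite-size criterion for percolation that is uniform over transitive weighted graphs with a polynomial isoperimetric inequality, regardless of their degree or range. The same argument bounds the tail of finite clusters in terms of the weighted isoperimetric profile.
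\end{abstract}
\maketitle

\section{Introduction}

Much of our understanding of supercritical percolation rests on the principle that an infinite cluster can be detected inside a bounded window. For the nearest-neighbour model this is the theorem of Grimmett and Marstrand \cite{GM}. It is the starting point of the renormalisation arguments that describe the isoperimetry of the cluster and the random walk on it, see for instance \cite{BM,Pete}.

In long-range percolation (LRP) the principle takes the form of a \emph{truncation}: one would like a supercritical model to remain supercritical when its long edges are removed. For example, Mitsche and Scali \cite{MS} obtain their isoperimetric inequality and mixing time estimate by first analysing a supercritical truncation and then attaching the rest of the graph to it. For summable kernels, such a truncation has been available only in special cases. Meester and Steif \cite{MeSt} treated exponentially decaying kernels, Berger \cite{Berger} kernels behaving like $\|x\|^{-s}$ with $d<s<2d$, and B\"aumler \cite{Baumler} kernels that are $O(\|x\|^{-2d})$ and invariant under the symmetries of the lattice. The general case was left open in \cite{Baumler} and, to our knowledge, has remained so. We settle it here.

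\subsection{Model and main results}
A \emph{weighted graph} is a countably infinite set $\V$ with a symmetric function $J\colon\V\times\V\to[0,\infty)$ that vanishes on the diagonal. We call it \emph{transitive} if the bijections preserving $J$ act transitively on $\V$. Under the measure $\bP_J$, each pair $\{x,y\}$ is an open edge with probability $1-e^{-J(x,y)}$, independently of the other pairs. Let $\cC_x$ be the cluster of $x$. In the transitive case we write $\cC$ for the cluster of a fixed vertex, and set
\[
\theta(J)\coloneqq\bP_J(|\cC|=\infty),\qquad \beta_c(J)\coloneqq\inf\{\beta>0\colon\theta(\beta J)>0\}.
\]
A \textbf{kernel} on $\Z^d$ is a function $J\colon\Z^d\to[0,\infty)$ with $J(0)=0$ and $J(x)=J(-x)$. It defines the transitive weighted graph $J(x,y)=J(x-y)$. Its \textbf{truncation} is $J^N(x)\coloneqq J(x)\mathbf 1\{\|x\|_\infty\le N\}$. Our main result is the following.

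\begin{thm}\label{thm:trunc}
Let $d\ge2$ and let $J$ be a kernel on $\Z^d$ whose support is not contained in a line through the origin. Then
\[
\lim_{N\to\infty}\theta(\beta J^N)=\theta(\beta J)\quad\text{for every }\beta>\beta_c(J),\qquad\text{and hence}\qquad \lim_{N\to\infty}\beta_c(J^N)=\beta_c(J).
\]
If $J$ is summable, both conclusions hold with $J^N$ replaced by any sequence of kernels converging to $J$ in $\ell^1(\Z^d)$.
\end{thm}

The assumption on the support cannot be dropped. Without it every truncation is one-dimensional and does not percolate, although $J$ itself may.

We deduce Theorem \ref{thm:trunc} from a statement that makes no reference to $\Z^d$. For $A,B\subseteq\V$ let $J(A,B)\coloneqq\sum_{x\in A,y\in B}J(x,y)$, and define the total weight and the \textbf{isoperimetric profile} by
\[
\|J\|\coloneqq\sup_xJ(\{x\},\V),\qquad \Phi_J(v)\coloneqq\inf\{J(A,A^c)\colon v\le|A|<\infty\}.
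\]
For $a,\alpha\in(0,1]$, let $\mathscr W(a,\alpha)$ be the class of transitive weighted graphs with $\|J\|\le1/a$ and $\Phi_J(v)\ge av^\alpha$ for all $v\ge1$.

\begin{thm}\label{thm:criterion}
For all $a,\alpha,\delta\in(0,1]$ there exists $M<\infty$ such that every $J\in\mathscr W(a,\alpha)$ satisfies
\[
\theta\big((1+\delta)J\big)\ge\bP_J(|\cC|\ge M)-\delta .
\]
\end{thm}

The point is that $M$ does not depend on the graph. A vertex may have infinitely many potential neighbours, with arbitrarily small weights and at arbitrary distances. The proof also gives the following bound on finite clusters.

\begin{thm}\label{thm:tail}
Let $J$ be a transitive weighted graph with $\|J\|<\infty$ and let $\beta_1>\beta_c(J)$. There exists $c>0$ such that, for all $\beta\ge\beta_1$ and $v\ge1$,
\[
\bP_{\beta J}(v\le|\cC|<\infty)\le2\exp\{-c\,\Phi_J(v)\}.
\]
\end{thm}

As an application we obtain an isoperimetric inequality for LRP with a general kernel. Let $\Lambda_n\coloneqq[-n/2,n/2]^d\cap\Z^d$, and let $E(A,A^c)$ be the set of open edges leaving $A$.

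\begin{cor}\label{cor:iso}
Let $d\ge2$, let $J$ be a summable kernel whose support generates $\Z^d$, and let $\beta>\beta_c(J)$. There exist $c,C>0$ such that, $\bP_{\beta J}$-almost surely for all large $n$, every finite connected set $A$ that meets $\Lambda_n$ and has $\Phi_J(|A|)\ge C\log n$ satisfies
\[
|E(A,A^c)|\ge c\,\frac{\Phi_J(|A|)}{\log|A|}.
\]
If $d\ge3$, the infinite cluster is almost surely transient.
\end{cor}

\begin{obs}
In Corollary \ref{cor:iso} we have $\Phi_J(v)\ge cv^{(d-1)/d}$, so all connected sets of size at least $C'(\log n)^{d/(d-1)}$ are covered. We do not remove the factor $\log|A|$, and we do not estimate mixing times in boxes. None of our results concerns $\beta=\beta_c$.
\end{obs}

\subsection{Overview of the proof and related work}
Call a cluster \emph{large} if it has at least $M$ vertices. Suppose that large clusters have positive density, while clusters of intermediate size are rare. We call this a \emph{gap}. The main step, Proposition \ref{prop:contact}, shows that after a small increase of the weights every finite set $S$ is attached to a large cluster, except with probability exponentially small in $\Phi_J(|S|)$. We prove it by exploring clusters one at a time, always at a pair of vertices that has a fair chance of joining the side of $S$ to the side of the large clusters. Isoperimetry supplies many such pairs. The difficulty is that a failed attempt leaves behind a stray cluster, which may obstruct later attempts. We therefore make the stray clusters into targets as well, and show that a suitably capped measure of their size has negative drift.

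A cluster with that many contacts is unlikely to stop growing before it reaches size $M^{1+\alpha/2}$. This produces a new gap at the larger scale. The increase of the weights needed at scale $M$ is a negative power of $M$, so the argument can be iterated forever. The exploration never has to be confined to a box, which is why long edges cause no trouble.

The closest earlier works concern unweighted, locally finite transitive graphs. For these, Theorem \ref{thm:tail} is the supercritical sharpness theorem of Diskin, Easo, Ramanan Radhakrishnan, Sudakov and Tassion \cite{DERST}, and anchored isoperimetry without a logarithmic loss is the subject of \cite{DLRSV}. Our strategy of using isoperimetry to find places likely to be joined to both sides, and sprinkling there, is inspired by \cite{DERST}. Sprinkling onto an explored cluster goes back to \cite{GM}. Theorem \ref{thm:criterion} is a weighted counterpart of the theorem of Easo and Hutchcroft \cite{EH} that proves Schramm's locality conjecture, and we use neither \cite{DERST} nor \cite{EH} as an input. Growing clusters through successive sprinklings appears in \cite{BT,EH}. Lemma \ref{lem:repulsion} is a finite-volume form of the cluster repulsion used in \cite{Pete,Hutchcroft}, and the counting in Section \ref{sect:iso} is an argument of Kesten presented in \cite{Pete}. For LRP with polynomially decaying kernels, the decay of finite clusters was studied in \cite{JKM,MK1}, and locality in \cite{MK2}.

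For non-summable $J$, Theorem \ref{thm:trunc} is the truncation question of \cite{SSV,FdL}, see \cite{HST} for recent work. We include this case because it takes only a few lines, and claim no priority for it.

\medskip
\noindent\textbf{Notation.} A \emph{cluster off $U$} is a cluster of the configuration restricted to $\V\setminus U$, and $\cC_x^U$ is the one containing $x$. Given $M\in[1,\infty]$, we write $\cL^U$ for the union of the clusters off $U$ with at least $M$ vertices. We set $u/M=0$ if $M=\infty$. The symbols $\PP$ and $\EE$ refer to spaces carrying several independent configurations.

\medskip
\noindent\textbf{Organisation.} Section \ref{sect:prelim} contains two elementary lemmas. The exploration is carried out in Section \ref{sect:explore}, and Theorems \ref{thm:criterion} and \ref{thm:tail} are proved in Section \ref{sect:criterion}. Section \ref{sect:trunc} proves Theorem \ref{thm:trunc} for summable kernels, Section \ref{sect:iso} proves Corollary \ref{cor:iso}, and Section \ref{sect:nonsum} treats non-summable kernels.

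\section{Preliminary results}\label{sect:prelim}

\subsection{Sprinkling}
The union of independent configurations with laws $\bP_J$ and $\bP_{J'}$ has law $\bP_{J+J'}$. If $A$ and $B$ are disjoint, the $\bP_J$-probability that no open edge joins them is $e^{-J(A,B)}$. We use these facts, and Harris' inequality for increasing events, throughout.

\subsection{Auxiliary lemmas}
The first lemma says that, if clusters of intermediate size are rare, then those created by deleting a set $U$ have a heavy boundary towards $U$.

\begin{lem}\label{lem:close}
For all $U\subseteq\V$, $x\notin U$, $r\ge0$ and $v\ge1$,
\[
\bP_J\big(v\le|\cC_x^U|<M,\ J(\cC_x^U,U)\le r\big)\le e^{r}\,\bP_J(v\le|\cC_x|<M).
\]
\end{lem}
\begin{proof}
Given $\cC_x^U$, with probability $e^{-J(\cC_x^U,U)}$ no open edge joins it to $U$. In that case $\cC_x=\cC_x^U$.
\end{proof}

The second lemma says that a cluster with many contacts to large clusters must absorb many of them.

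\begin{lem}\label{lem:repulsion}
Fix a configuration $\omega$ and let $\cL$ be the union of its clusters with at least $M$ vertices. Let $\xi$ have law $\bP_{\eps J}$, and let $K$ be the cluster of a given vertex $x$ in $\omega\cup\xi$. For all $u<\infty$ and $m\ge0$,
\[
\PP\big(|K|\le u,\ J(K,\cL\setminus K)\ge m\big)\le2^{u/M}e^{-\eps m/2}.
\]
\end{lem}
\begin{proof}
Enumerate all pairs of vertices, and start from the $\omega$-cluster of $x$. At each step, take the first untested pair $e$ with exactly one endpoint in the current set and test whether it is open in $\xi$. If so, add the $\omega$-cluster of its outer endpoint to the current set.

Define a process that starts from $1$ and changes only when the outer endpoint lies in $\cL$. It is then multiplied by $e^{\eps J(e)/2}$ if $e$ is closed, and by $1/2$ if $e$ is open. With $y=e^{-\eps J(e)/2}$, the mean of this factor is $y+(1-y^2)/2\le1$, so the process is a non-negative supermartingale.

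On the event in the statement, the current set is eventually equal to $K$, and every pair leaving $K$ is tested and found closed. The factor $1/2$ occurs at most $u/M$ times, since each occurrence adds at least $M$ vertices. Hence the limit of the process is at least $2^{-u/M}e^{\eps m/2}$, and Markov's inequality gives the claim.
\end{proof}

\section{Contacts with large clusters}\label{sect:explore}

Let $\rho,\eps\in(0,1]$, $1\le V_1\le V_2<\infty$ and $M\in[1,\infty]$. We say that $J$ has a \textbf{gap} with parameters $(\rho,\eps,V_1,V_2,M)$ if, for every $x\in\V$,
\begin{align}
\bP_J(|\cC_x|\ge M)&\ge\rho,\label{G0}\\
\bP_J(V_1\le|\cC_x|<M)&\le\exp\{-\eps^{-3}\},\label{G1}\\
\bP_J(V_2\le|\cC_x|<M)&\le\exp\{-V_1\eps^{-6}\}.\label{G2}
\end{align}
The main result of this section is the following.

\begin{prop}\label{prop:contact}
For all $D\ge1$ and $\rho\in(0,1]$ there exists $\eps_*=\eps_*(D,\rho)\in(0,1/8]$ with the following property. Suppose that $\eps\le\eps_*$, that $\|J\|\le D$, and that $J$ has a gap with parameters $(\rho,\eps,V_1,V_2,M)$. Then, for every finite non-empty $S\subseteq\V$,
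\[
\bP_{(1+2\eps)J}\big(\text{no open edge joins }S\text{ to }\cL^S\big)\le\exp\Big\{1-\frac{\eps^{11}\,\Phi_J(|S|)}{V_1V_2}\Big\}.
\]
\end{prop}

In the rest of the section, $\eps$ is assumed small in terms of $D$ and $\rho$ only. We set
\[
R\coloneqq V_1\eps^{-3},\qquad r\coloneqq V_1\eps^{-5},\qquad w\coloneqq\rho/8 .
\]
If $|S|<R$, then $\Phi_J(|S|)\le DR$ and the bound is trivial. So we assume $|S|\ge R$. Fix a finite set $\Lambda\supseteq S$. Let $\omega,\xi,\zeta$ be independent configurations, where $\omega$ has law $\bP_J$ and $\xi,\zeta$ have law $\bP_{\eps J}$.

\subsection{The state of the exploration}
A state consists of a set $U\supseteq S\cup\Lambda^c$ of \emph{explored} vertices, a partition of $U$ into \emph{blocks}, and a finite set $T$ of \emph{tested} pairs. One block, denoted by $X$, contains $\Lambda^c$. The other blocks are called \emph{stray}. Initially $X=\Lambda^c$, the only stray block is $S$, and $T=\emptyset$. The exploration will preserve two properties.
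\begin{itemize}
\item[(I1)] Given the past, the following are independent and have their original laws: $\omega$ on the pairs inside $U^c$, $\xi$ on the pairs meeting $U^c$, and $\zeta$ on the pairs outside $T$.
\item[(I2)] In $\omega\cup\xi\cup\zeta$, with $S$ contracted to a point, every stray block is connected. Every vertex of $X$ is connected to $\Lambda^c$ or to an $\omega$-connected subset of $\Lambda\setminus S$ with at least $M$ vertices.
\end{itemize}
Let $Y$ be the union of the stray blocks with at least $R$ vertices, and let $Z$ be the union of the other stray blocks. Thus $U$ is the disjoint union of $X$, $Y$ and $Z$. The \textbf{potential} of the state is
\[
H\coloneqq\sum_{O\text{ stray}}\min\{|O|,R\}.
\]
Note that $|Z|\le H$, and that $H\ge R$ as long as $S$ lies in a stray block.

\subsection{Classification of the unexplored vertices}
Fix a state. In this subsection all probabilities are conditional on the past. For $z\notin U$, let $C_z$ be the $\omega$-cluster of $z$ off $U$, and consider the events
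\[
A_z\coloneqq\{|C_z|\ge M\text{ or }J(C_z,X)\ge w\},\qquad B_z\coloneqq\{J(C_z,Y)\ge w\text{ or }J(C_z,Z)\ge r\}.
\]
Both are increasing in $\omega$. We say that $z$ is \textbf{anchored} if at least one of the following holds:
\begin{itemize}
\item $|C_z|\ge M$;
\item an edge of $\xi$ joins $C_z$ to $X\cup Y$;
\item edges of $\xi$ join $C_z$ to at least $R$ distinct vertices of $Z$.
\end{itemize}
The last possibility is likely when $J(C_z,Z)\ge r$. Indeed, given $C_z$, the number of vertices of $Z$ joined to it is a sum of independent Bernoulli variables. Since $\eps D\le1$, its mean $\mu$ is at least $\eps r/2=R/(2\eps)\ge2R$. By Chebyshev's inequality, on the event $\{J(C_z,Z)\ge r\}$ we have
\begin{equation}\label{eq:cheb}
\PP\big(\xi\text{ joins }C_z\text{ to fewer than }R\text{ vertices of }Z\ \big|\ C_z\big)\le4/\mu\le\eps^3 .
\end{equation}
Finally, we discard the vertices that are too close to $Z$. Let
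\[
\chi(z)\coloneqq\EE\big[J(C_z,Z)\,\mathbf 1\{|C_z|<V_2\}\big],\qquad Q\coloneqq\{z\notin U\colon\chi(z)>\eps^3\}.
\]

\begin{lem}\label{lem:class}
We have $|Q|\le\eps^{-3}DV_2|Z|$. Moreover, every $z\notin U\cup Q$ satisfies
\begin{gather}
\PP(A_z)+\PP(B_z)\ge\rho/2,\label{eq:dichotomy}\\
\EE\big[\min\{|C_z|,R\}\,\mathbf 1\{z\text{ is not anchored}\}\big]\le6\eps^3R.\label{eq:loss}
\end{gather}
\end{lem}
\begin{proof}
The bound on $|Q|$ follows from
\[
\sum_{z\notin U}\chi(z)=\sum_{u\notin U}J(\{u\},Z)\,\EE\big[|C_u|\,\mathbf 1\{|C_u|<V_2\}\big]\le V_2D|Z|.
\]
By (I1), Lemma \ref{lem:close} and \eqref{G1}--\eqref{G2}, we also have
\begin{align}
\PP\big(V_1\le|C_z|<M,\ J(C_z,U)\le2\eps^{-2}\big)&\le e^{2\eps^{-2}-\eps^{-3}}\le\eps^3,\label{eq:gap1}\\
\PP\big(V_2\le|C_z|<M,\ J(C_z,U)\le2r\big)&\le e^{2r-r/\eps}\le\eps^3.\label{eq:gap2}
\end{align}

To prove \eqref{eq:dichotomy}, resample $\omega$ independently on all pairs meeting $U$. This produces a configuration of law $\bP_J$, in which the cluster of $z$ has at least $M$ vertices with probability at least $\rho$. Suppose that this happens while $A_z$ and $B_z$ both fail. Then $|C_z|<M$, so a resampled open edge joins $C_z$ to $U$. Therefore one of three events occurs.
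\begin{itemize}
\item Such an edge goes to $X\cup Y$, although $J(C_z,X\cup Y)<2w$. This has probability at most $2w$.
\item Such an edge goes to $Z$, and $|C_z|<V_2$. This has probability at most $\chi(z)\le\eps^3$.
\item We have $V_2\le|C_z|<M$ and $J(C_z,U)\le2w+r$. This has probability at most $\eps^3$, by \eqref{eq:gap2}.
\end{itemize}
Hence $\rho\le\PP(A_z\cup B_z)+\rho/4+2\eps^3$, which gives \eqref{eq:dichotomy}.

To prove \eqref{eq:loss}, note that clusters with $|C_z|<V_1$ contribute at most $V_1=\eps^3R$. It thus suffices to show that the event that $|C_z|\ge V_1$ and $z$ is not anchored has probability at most $5\eps^3$. On this event $|C_z|<M$. With $j_1=J(C_z,X\cup Y)$ and $j_2=J(C_z,Z)$, we split it into five cases.
\begin{enumerate}
\item $j_1\ge\eps^{-2}$. No edge of $\xi$ joins $C_z$ to $X\cup Y$, so the probability is at most $e^{-1/\eps}\le\eps^3$.
\item $j_2\ge r$. The probability is at most $\eps^3$, by \eqref{eq:cheb}.
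\item $j_1<\eps^{-2}$, $j_2<r$ and $|C_z|\ge V_2$. The probability is at most $\eps^3$, by \eqref{eq:gap2}.
\item $j_2\ge1$ and $|C_z|<V_2$. The probability is at most $\chi(z)\le\eps^3$.
\item $j_1<\eps^{-2}$ and $j_2<1$. The probability is at most $\eps^3$, by \eqref{eq:gap1}.
\end{enumerate}
These cases are exhaustive, and the proof is complete.
\end{proof}

\subsection{One step of the exploration}
Suppose that $S$ lies in a stray block. Define
\[
\mathcal A\coloneqq X\cup\{z\notin U\colon\PP(A_z)\ge\rho/4\}.
\]
Its complement contains $S$ and is contained in $\Lambda$. Hence
\begin{equation}\label{eq:cut}
J(\mathcal A^c,\mathcal A)\ge\Phi_J(|S|).
\end{equation}
A pair $\{x,y\}$ with $x\notin\mathcal A$ and $y\in\mathcal A$ is \textbf{admissible} if it does not belong to $T$ and does not meet $Z\cup Q$. By \eqref{eq:dichotomy}, an admissible pair satisfies
\begin{equation}\label{eq:admissible}
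\big(x\in Y,\ \text{ or }\ x\notin U\text{ and }\PP(B_x)\ge\rho/4\big)\quad\text{and}\quad\big(y\in X,\ \text{ or }\ y\notin U\text{ and }\PP(A_y)\ge\rho/4\big).
\end{equation}

A step is \emph{possible} if the admissible pairs have total weight greater than $1$. It is then performed as follows, all choices being made by a deterministic rule.
\begin{enumerate}
\item Choose a finite set $F$ of admissible pairs with total weight in $[1,1+D]$. Reveal $\zeta$ on $F$ and add $F$ to $T$. If no pair of $F$ is open in $\zeta$, the step ends.
\item Otherwise choose an open pair $\{x,y\}\in F$, with $x\notin\mathcal A$. For each $z\in\{x,y\}\setminus U$, reveal $C_z$ and the edges of $\xi$ between $C_z$ and $U$.
\item Form a single block out of these new clusters, the blocks containing $x$ or $y$, and the blocks joined to the new clusters by $\xi$. If a new cluster has at least $M$ vertices, merge this block with $X$. Add the new clusters to $U$.
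\end{enumerate}
Revealing $C_z$ involves only pairs that meet $C_z$, so (I1) is preserved. The edge $\{x,y\}$ of $\zeta$ and the revealed edges of $\xi$ show that (I2) is preserved.

\begin{lem}\label{lem:drift}
Let $\Delta$ be the change of the potential in one step. Then $\Delta\le R$ and, conditionally on the past, $\EE[e^{\Delta/R}]\le1-\eps^4$.
\end{lem}
\begin{proof}
If no pair of $F$ is open then $\Delta=0$. Some pair is open with probability at least $1-e^{-\eps}\ge\eps/2$. Condition on this event and on the chosen pair $\{x,y\}$. This does not affect the laws of $\omega$ and $\xi$.

We first bound the increase. If some $z\in\{x,y\}\setminus U$ is anchored, then either the new block becomes part of $X$, or it absorbs stray blocks of total potential at least $R$. In both cases $\Delta\le0$. Otherwise, $\Delta$ is at most the minimum of $R$ and the number of newly explored vertices. Thus $\Delta\le R$. Since $x,y\notin Q$, we also obtain from \eqref{eq:loss} that
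\begin{equation}\label{eq:up}
\EE[\Delta_+]\le12\eps^3R .
\end{equation}

Next we show that the potential decreases with much higher probability. Consider the two events
\begin{align*}
G_1&\coloneqq\{y\in X,\text{ or }|C_y|\ge M,\text{ or }\xi\text{ joins }C_y\text{ to }X\},\\
G_2&\coloneqq\{x\in Y,\text{ or }\xi\text{ joins }C_x\text{ to }Y,\text{ or }\xi\text{ joins }C_x\text{ to at least }R\text{ vertices of }Z\}.
\end{align*}
On $G_1\cap G_2$ the new block becomes part of $X$, and it absorbs stray blocks of total potential at least $R$. So $\Delta\le-R$ on this event.

Interpret $A_y$ as the sure event if $y\in X$, and $B_x$ as the sure event if $x\in Y$. By \eqref{eq:admissible} and Harris' inequality, $\PP(A_y\cap B_x)\ge\rho^2/16$. Given $\omega$, the events $G_1$ and $G_2$ are independent, because they depend on the pairs going to $X$ and to $Y\cup Z$ respectively. On $A_y\cap B_x$, each has conditional probability at least $1-e^{-\eps w}\ge\eps w/2$. Here we use \eqref{eq:cheb} in the case $J(C_x,Z)\ge r$. Therefore
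\begin{equation}\label{eq:down}
\PP(\Delta\le-R)\ge\frac{\rho^2}{16}\Big(\frac{\eps w}{2}\Big)^2=2^{-12}\rho^4\eps^2 .
\end{equation}

For $s\le1$ we have $e^s\le1+2s_+-\frac12\mathbf 1\{s\le-1\}$. Combining this with \eqref{eq:up} and \eqref{eq:down}, and removing the conditioning on an open pair, we obtain
\[
\EE[e^{\Delta/R}]\le1-\frac\eps2\big(2^{-13}\rho^4\eps^2-24\eps^3\big)\le1-\eps^4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contact}]
Let $n\coloneqq\lfloor\eps^7\Phi_J(|S|)/(V_1V_2)\rfloor$. We run the exploration until either $S$ is absorbed into $X$ or $n$ steps have been made.

We first check that the steps are possible. After $t<n$ steps we have $|Z|\le H\le(t+1)R$. By Lemma \ref{lem:class}, the pairs meeting $Z\cup Q$ have total weight at most
\[
D(1+\eps^{-3}DV_2)(t+1)R\le2D^2\eps^{-6}V_1V_2(t+1).
\]
The pairs of $T$ have total weight at most $(1+D)t$. The sum of these two quantities is less than $\eps^{-7}V_1V_2(t+1)-1\le\Phi_J(|S|)-1$. By \eqref{eq:cut}, the admissible pairs have total weight greater than $1$.

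Let $H_t$ be the potential after $t$ steps, and let $W_t$ be the event that $S$ is still in a stray block at that time. Since $H_0=R$, Lemma \ref{lem:drift} gives $\EE[e^{H_n/R}\mathbf 1_{W_n}]\le e(1-\eps^4)^n$. On $W_n$ we have $H_n\ge R$, and so
\[
\PP(W_n)\le e^{-\eps^4n}\le\exp\Big\{1-\frac{\eps^{11}\Phi_J(|S|)}{V_1V_2}\Big\}.
\]

The configuration $\omega\cup\xi\cup\zeta$ has law $\bP_{(1+2\eps)J}$. Outside $W_n$, property (I2) provides an open path from $S$ to $\Lambda^c$, or to a connected subset of $\Lambda\setminus S$ with at least $M$ vertices. Considering its last exit from $S$, we find an open edge from $S$ to a cluster off $S$ that meets $\Lambda^c$ or has at least $M$ vertices. Almost surely only finitely many open edges leave $S$. Hence, as $\Lambda\uparrow\V$, this event decreases to the event that an open edge joins $S$ to $\cL^S$.
\end{proof}

\section{The finite-size criterion}\label{sect:criterion}

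\subsection{From contacts to cluster sizes}
We now turn Proposition \ref{prop:contact} into a bound on the law of the cluster size. It is essential that the bound remains useful somewhat beyond the scale $M$.

\begin{prop}\label{prop:step}
Under the assumptions of Proposition \ref{prop:contact}, for all $\beta\ge1+3\eps$, $x\in\V$ and $1\le v\le u<\infty$,
\[
\bP_{\beta J}(v\le|\cC_x|\le u)\le2^{1+u/M}\exp\Big\{-\frac{\eps^{13}\,\Phi_J(v)}{V_1V_2}\Big\}.
\]
\end{prop}
\begin{proof}
Let $\kappa\coloneqq\eps^{11}\Phi_J(v)/(V_1V_2)$. We may assume $\kappa\ge4$, as otherwise the bound exceeds $1$. Let $S$ be finite with $|S|\ge v$. Given the configuration off $S$, the $\bP_{(1+2\eps)J}$-probability that no open edge joins $S$ to $\cL^S$ is at least $e^{-2J(S,\cL^S)}$. By Proposition \ref{prop:contact},
\begin{equation}\label{eq:half}
\bP_{(1+2\eps)J}\big(J(S,\cL^S)<\kappa/4\big)\le e^{\kappa/2}e^{1-\kappa}\le1/2 .
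\end{equation}
By monotonicity, the same holds under $\bP_{(\beta-\eps)J}$.

Let $\omega$ and $\xi$ be independent, with laws $\bP_{(\beta-\eps)J}$ and $\bP_{\eps J}$. Define $K$ and $\cL$ as in Lemma \ref{lem:repulsion}, so that $K$ has the law of $\cC_x$ under $\bP_{\beta J}$. The event $\{K=S\}$ depends only on the pairs meeting $S$. On this event $\cL\setminus K$ equals the set $\cL^S$ of $\omega$, which depends only on the other pairs. Summing \eqref{eq:half} over $S$ and then applying Lemma \ref{lem:repulsion}, we get
\[
\tfrac12\,\PP(v\le|K|\le u)\le\PP\big(|K|\le u,\ J(K,\cL\setminus K)\ge\kappa/4\big)\le2^{u/M}e^{-\eps\kappa/8}.
\]
The claim follows since $\eps\le1/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Choose $\beta_0\in(\beta_c(J),\beta_1)$ and let $\rho=\theta(\beta_0J)>0$. Take $\eps\le\eps_*(1+\beta_0\|J\|,\rho)$ with $(1+3\eps)\beta_0\le\beta_1$. Since $\bP_{\beta_0J}(v\le|\cC|<\infty)\to0$ as $v\to\infty$, we can choose $V_1$, and then $V_2$, so that $\beta_0J$ has a gap with parameters $(\rho,\eps,V_1,V_2,\infty)$. Apply Proposition \ref{prop:step} to $\beta_0J$ and let $u\to\infty$.
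\end{proof}

\subsection{Induction on scales}
Fix $a,\alpha,\delta\in(0,1]$, and set
\[
D\coloneqq2/a,\qquad\rho\coloneqq\delta/2,\qquad\eps\coloneqq\min\{\eps_*(D,\rho),\delta/6\},\qquad\gamma\coloneqq\alpha/2 .
\]
The next lemma shows that a single, sufficiently wide gap forces percolation.

\begin{lem}\label{lem:induction}
For all $1\le V_1\le V_2<\infty$ there exists $M_0<\infty$ such that every $J\in\mathscr W(a,\alpha)$ having a gap with parameters $(\delta,\eps,V_1,V_2,M_0)$ satisfies
\[
\theta\big((1+\delta)J\big)\ge\bP_J(|\cC|\ge M_0)-\delta/2 .
\]
\end{lem}
\begin{proof}
Choose an integer $v_0$ such that, for all real $v\ge v_0$,
\begin{gather}
4\exp\Big\{-\frac{a\eps^{13}v^\alpha}{V_1V_2}\Big\}\le e^{-v^\gamma},\qquad 2^{1+v^\gamma}e^{-av^{3\alpha/4}}\le e^{-v^\gamma},\label{eq:v0a}\\
\sum_{u\in\mathbb N,\,u\ge v}e^{-u^\gamma}\le e^{-v^{\gamma/2}}\le\delta/2.\label{eq:v0b}
\end{gather}
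Let $b\coloneqq13+6/\gamma+(6/\gamma+6)(2/\gamma)$. For $k\ge0$ define the scales
\[
M_k\coloneqq M_0^{(1+\gamma)^k},\qquad\eps_k\coloneqq M_k^{-\alpha/(4b)},\qquad V_{1,k}\coloneqq\eps_k^{-6/\gamma},\qquad V_{2,k}\coloneqq(V_{1,k}\,\eps_k^{-6})^{2/\gamma}.
\]
They are chosen so that
\begin{equation}\label{eq:scales}
V_{1,k}^{\gamma/2}=\eps_k^{-3},\qquad V_{2,k}^{\gamma/2}=V_{1,k}\,\eps_k^{-6},\qquad \eps_k^{-13}V_{1,k}V_{2,k}=M_k^{\alpha/4}.
\end{equation}
Set $\beta_0\coloneqq1+3\eps$ and $\beta_{k+1}\coloneqq(1+3\eps_k)\beta_k$. We take $M_0\ge v_0$ so large that $\eps_k\le\eps$, $V_{1,k}\ge v_0$ and $\beta_k\le1+\delta$ for all $k$. This is possible because $\sum_k\eps_k\to0$ as $M_0\to\infty$.

We claim that, for every $k\ge0$,
\begin{equation}\label{eq:Hk}
\bP_{\beta J}(|\cC|=v)\le e^{-v^\gamma}\qquad\text{for all }\beta\ge\beta_k\text{ and }v_0\le v<M_k .
\end{equation}
For $k=0$ this follows from Proposition \ref{prop:step} with $u=v$ and the first inequality in \eqref{eq:v0a}.

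Assume \eqref{eq:Hk} for some $k$. We check that $\beta_kJ$ has a gap with parameters $(\rho,\eps_k,V_{1,k},V_{2,k},M_k)$. By monotonicity and \eqref{eq:v0b},
\[
\bP_{\beta_kJ}(|\cC|\ge M_k)\ge\bP_J(|\cC|\ge v_0)-\delta/2\ge\rho,
\]
which is \eqref{G0}. Conditions \eqref{G1} and \eqref{G2} follow from \eqref{eq:Hk}, \eqref{eq:v0b} and \eqref{eq:scales}. Also $\|\beta_kJ\|\le D$, so Proposition \ref{prop:step} applies to $\beta_kJ$.

Let $\beta\ge\beta_{k+1}$ and $M_k\le v<M_{k+1}$. Then $v/M_k\le M_k^\gamma\le v^\gamma$, and therefore
\[
\bP_{\beta J}(|\cC|=v)\le2^{1+v^\gamma}\exp\{-av^\alpha M_k^{-\alpha/4}\}\le2^{1+v^\gamma}e^{-av^{3\alpha/4}}\le e^{-v^\gamma}.
\]
For $v_0\le v<M_k$ the bound is already contained in \eqref{eq:Hk}. This proves the claim for $k+1$.

Consequently $\bP_{(1+\delta)J}(|\cC|=v)\le e^{-v^\gamma}$ for all $v\ge v_0$. By \eqref{eq:v0b} and monotonicity,
\[
\theta\big((1+\delta)J\big)\ge\bP_{(1+\delta)J}(|\cC|\ge v_0)-\delta/2\ge\bP_J(|\cC|\ge M_0)-\delta/2.\qedhere
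\]
\end{proof}

It remains to find the first gap, which we do by compactness.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that the theorem fails. Then for every $m\in\mathbb N$ there exists $J_m\in\mathscr W(a,\alpha)$ with
\begin{equation}\label{eq:contra}
\theta\big((1+\delta)J_m\big)<\bP_{J_m}(|\cC|\ge m)-\delta .
\end{equation}
In particular $\bP_{J_m}(|\cC|\ge m)>\delta$. Along a subsequence, $\bP_{J_m}(|\cC|=v)$ converges to a limit $p_v$ for every $v\in\mathbb N$, and $\sum_vp_v\le1$. Choose $V_1$, and then $V_2\ge V_1$, such that
\[
\sum_{v\ge V_1}p_v<\exp\{-\eps^{-3}\},\qquad\sum_{v\ge V_2}p_v<\exp\{-V_1\eps^{-6}\}.
\]
Let $M_0$ be given by Lemma \ref{lem:induction}. Conditions \eqref{G1} and \eqref{G2} with $M=M_0$ involve only finitely many values of $|\cC|$. So for all large $m\ge M_0$ in the subsequence, $J_m$ has a gap with parameters $(\delta,\eps,V_1,V_2,M_0)$. Lemma \ref{lem:induction} then contradicts \eqref{eq:contra}.
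\end{proof}

\section{The truncated model}\label{sect:trunc}

We return to $\Z^d$. Suppose that a kernel $J$ is at least $c>0$ on $k\ge2$ linearly independent vectors. The edges in these directions form disjoint copies of the lattice $\Z^k$. By the isoperimetric inequality in $\Z^k$ and the subadditivity of $v\mapsto v^{(k-1)/k}$,
\begin{equation}\label{eq:lattice}
\Phi_J(v)\ge c\,v^{(k-1)/k}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:trunc}, summable kernels]
Let $J_N$ be kernels converging to $J$ in $\ell^1$. This includes the case $J_N=J^N$. Whether $|\cC|\ge M$ can be decided by revealing the edges at no more than $M$ vertices. Coupling the two explorations, we obtain for every $\beta>0$ and every integer $M$
\begin{equation}\label{eq:local}
\big|\bP_{\beta J_N}(|\cC|\ge M)-\bP_{\beta J}(|\cC|\ge M)\big|\le\beta M\|J_N-J\|_1\longrightarrow0 .
\end{equation}
Letting $N\to\infty$ and then $M\to\infty$ gives
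\begin{equation}\label{eq:usc}
\limsup_N\theta(\beta J_N)\le\theta(\beta J).
\end{equation}

Fix $\beta>\beta_c(J)$. The support of $J$ contains two linearly independent vectors. By \eqref{eq:lattice}, there exists $a>0$ such that $\beta'J_N\in\mathscr W(a,1/2)$ for all $\beta'\in[\beta/2,\beta]$ and all large $N$. Let $\delta\in(0,1]$ and $\beta'=\beta/(1+\delta)$, and let $M$ be an integer given by Theorem \ref{thm:criterion}. Using \eqref{eq:local}, we find
\[
\liminf_N\theta(\beta J_N)\ge\lim_N\bP_{\beta'J_N}(|\cC|\ge M)-\delta\ge\theta(\beta'J)-\delta .
\]
By Theorem \ref{thm:tail}, the continuous functions $\beta\mapsto\bP_{\beta J}(|\cC|\ge v)$ converge to $\theta(\beta J)$ locally uniformly on $(\beta_c(J),\infty)$ as $v\to\infty$. Hence $\theta(\beta J)$ is continuous there. Letting $\delta\to0$ and recalling \eqref{eq:usc}, we conclude that $\theta(\beta J_N)\to\theta(\beta J)>0$. In particular $\limsup_N\beta_c(J_N)\le\beta_c(J)$.

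The reverse inequality is immediate for truncations. In general we use the mean-field bound of \cite[Theorem 1.1]{DCT}: for a summable kernel $I$ and $\beta>\beta_c(I)$, one has $\theta(\beta I)\ge1-\beta_c(I)/\beta$. If $\liminf_N\beta_c(J_N)<\beta<\beta_c(J)$, this gives $\limsup_N\theta(\beta J_N)>0=\theta(\beta J)$, contradicting \eqref{eq:usc}.
\end{proof}

\begin{obs}
The lattice entered only through \eqref{eq:lattice}. The same proof therefore applies to a summable symmetric kernel on any countable group, provided that some finite part of its support generates a subgroup that is not virtually cyclic. Such a subgroup has at least quadratic growth, so the inequality of Coulhon and Saloff-Coste \cite{CSC} gives \eqref{eq:lattice} with exponent $1/2$.
\end{obs}

\section{The isoperimetric inequality}\label{sect:iso}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
Let $A$ be a set with $|A|=v\ge2$. The probability that $E(A,A^c)$ equals a given finite set $F$ of pairs is
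\[
e^{-\beta J(A,A^c)}\prod_{f\in F}\big(e^{\beta J(f)}-1\big).
\]
The sum of $e^{\beta J(f)}-1$ over all pairs $f$ leaving $A$ is at most $v^{C_1}$, for a constant $C_1=C_1(\beta,J)>0$. Hence, for $k\ge0$,
\[
\bP_{\beta J}(|E(A,A^c)|\le k)\le e^{-\beta J(A,A^c)}\sum_{j\le k}\frac{v^{C_1j}}{j!}\le3v^{C_1k}e^{-\beta J(A,A^c)}.
\]
This event is independent of the event that $A$ is connected. Moreover, $e^{-\beta J(A,A^c)}$ times the probability that $A$ is connected is the probability that $A$ is a cluster. Summing over $A\ni x$ and using Theorem \ref{thm:tail}, whose constant we call $c_1$, we get
\[
\bP_{\beta J}\big(\exists A\ni x\text{ connected}\colon|A|=v,\ |E(A,A^c)|\le k\big)\le3v^{C_1k}\,\bP_{\beta J}(|\cC|=v)\le6v^{C_1k}e^{-c_1\Phi_J(v)}.
\]
For $k=c_1\Phi_J(v)/(2C_1\log v)$, the right-hand side equals $6e^{-c_1\Phi_J(v)/2}$. By \eqref{eq:lattice}, the series $\sum_ve^{-c_1\Phi_J(v)/4}$ converges. Summing over $x\in\Lambda_n$ and over all $v$ with $\Phi_J(v)\ge C\log n$ therefore gives $O(n^{d-c_1C/4})$. For $C$ large, the first claim follows from the Borel--Cantelli lemma.

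Now let $d\ge3$. By Theorem \ref{thm:trunc} we can choose $N$ such that $\beta>\beta_c(J^N)$ and the support of $J^N$ generates $\Z^d$. Apply the estimate above to $J^N$, together with \eqref{eq:lattice} and the Borel--Cantelli lemma. Almost surely, for each vertex $x$ of an infinite cluster of the truncated model there is $c_x>0$ such that every finite connected $A\ni x$ has at least $c_x|A|^{3/5}$ boundary edges. A connected graph of bounded degree with this property is transient, by Thomassen's theorem \cite{Thomassen}. The infinite cluster of the full model is unique \cite{GKN} and contains such a graph, so it is transient by Rayleigh monotonicity.
\end{proof}

\section{Non-summable kernels}\label{sect:nonsum}

If $\sum_xJ(x)=\infty$, every vertex has infinite degree, so $\beta_c(J)=0$ and $\theta(\beta J)=1$ for all $\beta>0$. The uniformity in Theorem \ref{thm:criterion} reduces this case to a comparison with a branching process.

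\begin{proof}[Proof of Theorem \ref{thm:trunc}, non-summable kernels]
Replacing $J$ by $\beta J$, it suffices to show that $\theta(J^N)\to1$. Let $z_1,z_2$ be linearly independent vectors in the support of $J$, and let $I$ be the restriction of $J/4$ to $\{\pm z_1,\pm z_2\}$. Fix $\lambda>1$ and define
\[
I_N(x)\coloneqq\lambda\,\frac{\min\{J^N(x),1\}}{\sum_y\min\{J^N(y),1\}} .
\]
The denominator diverges as $N\to\infty$. Thus $\|I_N\|=\lambda$, $\max_xI_N(x)\to0$, and $2(I+I_N)\le J^N$ for large $N$. By \eqref{eq:lattice}, the kernels $I+I_N$ all belong to a single class $\mathscr W(a,1/2)$.

Let $\delta\in(0,1]$ and let $M$ be given by Theorem \ref{thm:criterion}. Explore the cluster under $\bP_{I_N}$ until $M$ vertices have been found. As $\max_xI_N(x)\to0$, with probability tending to $1$ this exploration can be coupled to agree with that of a Galton--Watson tree with Poisson$(\lambda)$ offspring. Writing $q(\lambda)$ for the survival probability of this tree, we obtain
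\[
\liminf_N\theta(J^N)\ge\liminf_N\bP_{I+I_N}(|\cC|\ge M)-\delta\ge q(\lambda)-\delta .
\]
Letting $\delta\to0$ and then $\lambda\to\infty$ completes the proof.
\end{proof}

\end{document}
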